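\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\Ub}{\overline{U}}
\newcommand{\calE}{\mathscr{E}}
\newcommand{\calP}{\mathscr{P}}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}

\title[Banach representations and minimal parabolic subgroups]
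{Unitary Banach representations of $p$-adic reductive groups and their restriction to a minimal parabolic subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be any connected reductive group over a $p$-adic field and let $B$ be a minimal parabolic subgroup. We prove that an irreducible admissible unitary $p$-adic Banach representation of $G$ has finite length under $B$, that it is determined by the Jordan--H\"older factors of this restriction, and that it stays irreducible under $B$ if it is not a quotient of a proper parabolic induction. No hypothesis is made on the reduction modulo $p$. The proof attaches to a closed $B$-stable subspace an equivariant sheaf on a partial flag variety.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

The $p$-adic Langlands correspondence for $\GL_2(\Qp)$ passes through the Borel subgroup: what the $(\phi,\Gamma)$-module of a Galois representation describes is the restriction to this subgroup of the associated Banach representation \cite{BB,Co}. One therefore needs to know that this restriction loses nothing. Berger proved it in characteristic $p$ \cite[Th\'eor\`emes B and C]{Be} and deduced that the correspondence is compatible with reduction modulo $p$. For non-ordinary Banach representations of $\GL_2(\Qp)$, see \cite[Remarque III.48]{CD}.

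Pa\v{s}k\=unas \cite{Pa} extended Berger's results to $\GL_2(F)$. He also obtained statements for Banach representations whose reduction has finite length and suitable constituents. Modular analogues for $\mathrm{U}(2,1)$ and $\mathrm{SL}_2$ are in \cite{Xu,Da}. The published results that I know in higher rank concern induced representations, starting with those of Vign\'eras \cite{Vi}. The purpose of this article is to prove the $p$-adic form of Berger's two theorems for all reductive groups, split or not, and all irreducible admissible unitary Banach representations.

We first fix notation. The fields $F$ and $L$ are finite extensions of $\Qp$, and $G$ is the group of $F$-points of a connected reductive group. We choose a maximal split torus $S$, with centralizer $Z$ and Weyl group $W$, and a minimal parabolic subgroup $B=ZN$, with set of simple roots $\Delta$. A standard parabolic subgroup is written $P=MU$, and $\Nb$, $\Ub$ are the opposites of $N$, $U$. We use the same letter for an element of $W$ and a representative in $G$.

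A \emph{representation} is a continuous representation on an $L$-Banach space. Maps are continuous, subrepresentations are closed, and irreducible means topologically irreducible. A representation is \emph{unitary} if its topology comes from an invariant norm. If $\sigma$ is a representation of $P$, then $\Ind_P^G\sigma$ is the space of continuous functions $f:G\to\sigma$ such that $f(gh)=h^{-1}f(g)$ for $h\in P$. Representations of $M$ are inflated to $P$. We write $(\Ind_P^G\sigma)_0$ for the $B$-stable subspace of functions that vanish outside the open $B$-orbit of $G/P$.

As in \cite{AHV}, an irreducible admissible unitary representation is called \emph{right cuspidal} if it is not a quotient of any $\Ind_P^G\sigma$ with $P\neq G$ and $\sigma$ irreducible admissible unitary. This class contains the supercuspidal representations, those which are not subquotients of such an induction.

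\begin{thA}
Let $\Pi$ be an irreducible admissible unitary representation of $G$.
\begin{enumerate}
\item If $\Pi$ is right cuspidal, then $\Pi|_B$ is irreducible, and
\[ \Hom_B(\Pi,\Pi')=\Hom_G(\Pi,\Pi') \]
for every admissible unitary representation $\Pi'$ of $G$.
\item In general there is a pair $(P,\sigma)$, unique up to isomorphism, with $P$ standard and $\sigma$ right cuspidal, such that $\Pi$ is a quotient of $\Ind_P^G\sigma$. It is then the only irreducible quotient. The restriction $\Pi|_B$ has length at most $|W/W_M|$, and it contains $(\Ind_P^G\sigma)_0$, which is irreducible.
\end{enumerate}
\end{thA}

We shall see that the Jordan--H\"older theorem holds for these restrictions, although they need not be admissible. The next statement therefore makes sense.

\begin{thB}
Let $\Pi_1$ and $\Pi_2$ be admissible unitary representations of $G$ of finite length. If $\Pi_1|_B$ and $\Pi_2|_B$ have the same Jordan--H\"older factors, counted with multiplicity, then so do $\Pi_1$ and $\Pi_2$.
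\end{thB}

The reduction of $\Pi$ is not assumed to have finite length. Even for $\GL_2(\Qp)$, a supercuspidal $\Pi$ often reduces to principal series, which are reducible under $B$. So these theorems are not formal consequences of their modular analogues, and we work in characteristic $0$.

Chapter 1 collects background material. Chapter 2 studies $B$-stable subspaces of admissible representations of arbitrary length, and proves the following result.

\begin{thC}
Let $\Pi$ be an admissible unitary representation of $G$. Let $V\neq 0$ be a closed $B$-stable subspace that contains no nonzero $G$-stable subspace. Then there exist a standard $P\neq G$, a right cuspidal representation $\sigma$ of $M$, and a nonzero $G$-map $\Ind_P^G\sigma\to\Pi$ that sends $(\Ind_P^G\sigma)_0$ into $V$.
\end{thC}

Here is the idea. The translates of $V$ give each vector of $\Pi$ a support in $G/B$. We take a minimal union $Y$ of Schubert varieties near which vectors can be supported, and $P$ is its stabilizer. Translates of $Y$ usually meet each other. Nevertheless, the subspaces that they carry are linearly independent, and these form a sheaf on $G/P$. A codimension argument over the Iwasawa algebra shows that the sheaf has an invariant norm, and it is then induced from its stalk.

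In Chapter 3 we deduce Theorems A and B, and we end with some consequences, among them a $p$-adic analogue of Kirillov's conjecture for $\GL_n(F)$.

\section{Background and complements}

This chapter gathers what we need about Banach representations, Iwasawa modules and parabolic induction. For the structure of $G$ we refer to \cite{BT}.

\subsection{Admissible representations}

A representation $\Pi$ of a compact $p$-adic Lie group $K$ is \emph{admissible} if its dual $\Pi^*$ is finitely generated over the noetherian ring $\Zp[[K]][1/p]$. Subrepresentations of $\Pi$ then correspond to $L$-stable submodules of $\Pi^*$, and all of these are weakly closed \cite{ST}. Hence subrepresentations and quotients of $\Pi$ are admissible, and subrepresentations satisfy the descending chain condition.

A representation of $G$ is admissible if it is so under one, hence every, compact open subgroup. For a unitary $\Pi$ with unit ball $\Pi^0$, this means that $(\Pi^0/p^k)^K$ is finite for all $k$ and all open $K$.

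\begin{lemm}\label{strict}
Let $\Pi$ be an admissible representation of $K$.
\begin{enumerate}
\item Every $K$-map from $\Pi$ to a representation of $K$ has closed image.
\item A continuous $K$-invariant seminorm on $\Pi$ is equivalent to the distance to its kernel.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1) we may assume that the map is injective. The image of its transpose is then a weakly dense submodule of $\Pi^*$, so it equals $\Pi^*$, and the map is a closed embedding. For (2), apply (1) and the open mapping theorem to the map from $\Pi$ to its completion for the seminorm.
\end{proof}

In particular, a finite sum of closed subspaces of $\Pi$, each stable under some open subgroup, is closed.

We say that $g$ \emph{contracts} a group $H$ that it normalizes if $g^nhg^{-n}\to1$ for all $h\in H$. Fix $t\in S$ contracting $\Nb$. Fix also a compact open subgroup $J$ such that $J=\Nb_0(J\cap B)$ and $t\Nb_0t^{-1}\subset\Nb_0$, where $\Nb_0=J\cap\Nb$ (see \cite[Proposition 1.4.4]{Ca}). Put $\Nb_n=t^n\Nb_0t^{-n}$.

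The first part of the next lemma is a Banach version of the contraction argument of \cite[\S4]{Pa}.

\begin{lemm}\label{core}
Let $\Pi$ be an admissible unitary representation of $G$, and let $V,V'$ be closed $B$-stable subspaces.
\begin{enumerate}
\item If $V_0=\bigcap_{j\in J}jV$, then the increasing union of the $t^nV_0$ is dense in $V$.
\item The subspace $V+V'$ is closed.
\end{enumerate}
\end{lemm}

\begin{proof}
We have $t^nV_0=\bigcap_{u\in\Nb_n}uV$, so these subspaces of $V$ increase. The seminorm
\[ v\mapsto \sup_{j\in J}d(v,jV)=\sup_{u\in\Nb_0}d(v,uV) \]
is continuous and $J$-invariant, with kernel $V_0$. By Lemma \ref{strict}, it bounds $d(v,V_0)$ up to a constant $c$. Since $t$ is an isometry, we get
\[ d(v,t^nV_0)\leq c\sup_{u\in\Nb_n}d(u^{-1}v,V). \]
The right-hand side tends to $0$ if $v\in V$. This proves (1).

By Lemma \ref{strict} there is $c'$ such that every $x\in V_0+V_0'$ can be written $v+v'$, with $v\in V_0$ and $v'\in V_0'$ of norm at most $c'\|x\|$. The same constant works for $t^nV_0+t^nV_0'$. By (1), an element of the closure of $V+V'$ is the sum of a series whose terms lie in these subspaces and tend to $0$. Splitting each term proves (2).
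\end{proof}

The closed $B$-stable subspaces of $\Pi$ thus form a modular lattice, and the bijections $V/(V\cap V')\to(V+V')/V'$ are topological isomorphisms. The theorems of Schreier and Jordan--H\"older therefore apply to $\Pi|_B$.

\subsection{Codimension and multiplicity}\label{dimension}

Let $K$ be a uniform pro-$p$ group and put $\Lambda=\Zp[[K]]$. This ring is Auslander regular. The \emph{codimension} $j(D)$ of a finitely generated $\Lambda$-module $D$ is the least $i$ with $\Ext^i_\Lambda(D,\Lambda)\neq0$, and $j(0)=\infty$. We use the following facts. For the first three, see \cite[\S3]{Ve} and \cite[\S5]{AB}. The fourth is Gabber's maximality principle \cite[Theorem 1.14]{Bj}.

\begin{itemize}
\item[(D1)] If $D'\subset D$, then $j(D)=\min(j(D'),j(D/D'))$. The codimension is unchanged if $K$ is replaced by an open subgroup.
\item[(D2)] If $D$ has no $p$-torsion, then $j(D/p^nD)=j(D)+1$ for $n\geq1$.
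\item[(D3)] The ring $\gr\,\Fp[[K]]$ is a polynomial ring in $\dim K$ variables. If $pD=0$, then $j(D)=\dim K+1-\dim\gr D$.
\item[(D4)] Let $D$ be any $\Lambda$-module whose nonzero finitely generated submodules all have the same codimension $j_0$, and let $D^0$ be one of them. Then there is a largest finitely generated $D'$ with $D^0\subset D'\subset D$ and $j(D'/D^0)\geq j_0+2$.
\end{itemize}

If $\Pi$ is admissible, a \emph{lattice} in $\Pi^*$ is a finitely generated $\Lambda$-submodule $D$ with $D[1/p]=\Pi^*$. We put $j(\Pi)=j(D)$, which does not depend on $D$ by (D1).

Fix $j_0$. If $j(\Pi)\geq j_0$, let $e(\Pi)$ be the multiplicity of $\gr(D/pD)$ in dimension $\dim K-j_0$. It does not depend on $D$. Indeed, it suffices to compare lattices with $pD\subset D'\subset D$, and then the kernel and cokernel of $D'/pD'\to D/pD$ are both isomorphic to $D/D'$.

The function $e$ is additive in exact sequences, and $e(\Pi)=0$ if and only if $j(\Pi)>j_0$. If $\tau$ is a finite-dimensional representation of $K$, then its reduction is unipotent, so that
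\begin{equation}\label{tensor}
e(\Pi\otimes\tau)=\dim\tau\cdot e(\Pi).
\end{equation}

\subsection{Parabolic induction}\label{induction}

The functor $\Ind_P^G$ is exact and transitive, and it preserves admissible unitary representations. The subspace $(\Ind_P^G\sigma)_0$ generates $\Ind_P^G\sigma$ under $G$, by a partition of unity. By induction on the semisimple rank, every irreducible admissible unitary representation is a quotient of some $\Ind_P^G\sigma$ with $P$ standard and $\sigma$ right cuspidal.

Let $\sigma$ be an admissible unitary representation of $M$. Let $w$ run through the elements of $W$ of minimal length in $wW_M$, and put $N_w=N\cap w\Ub w^{-1}$. The Bruhat decomposition gives a finite filtration of $\Ind_P^G\sigma$ by closed $B$-stable subspaces. Its graded pieces are the spaces
\[ I_w(\sigma)=C_0(N_w,\sigma) \]
of continuous functions tending to $0$ at infinity, through $f\mapsto(n\mapsto f(nw))$. The group $N_w$ acts by translations. If $b\in B\cap M$, then $b'=wbw^{-1}$ lies in $B$ and acts by
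\[ (b'f)(n)=b\cdot f(b'^{-1}nb'). \]
We have $\dim N_w\leq\dim U$, with equality only for the open cell. In that case $I_w(\sigma)=(\Ind_P^G\sigma)_0$.

Choose $z\in S$, central in $M$ and contracting $\Ub$. Then $\zeta=wzw^{-1}$ contracts $N_w$. By admissibility, the orbits of $z$ on $\sigma^0/p^k$ are finite. The following proposition rests on the argument that Vign\'eras \cite{Vi} used modulo $p$; see also \cite{AH}.

\begin{prop}\label{cell}
Every closed $B$-stable subspace of $I_w(\sigma)$ has the form $C_0(N_w,\tau)$, where $\tau\subset\sigma$ is closed and stable under $B\cap M$.
\end{prop}

\begin{proof}
Put $H=N_w$. Choose a compact open subgroup $H_0$ such that the groups $H_n=\zeta^nH_0\zeta^{-n}$ decrease. Let $m\geq1$ and $A=\ZZ[H\rtimes\zeta^{m\ZZ}]$.

The $A$-module $C_c^\infty(H,\Fp)$ is simple. Indeed, a nonzero submodule contains a nonzero function supported in $H_{-n}$, for some multiple $n$ of $m$. As $H_{-n}$ is pro-$p$, the submodule contains $1_{H_{-n}}$, and this function is a generator. Next, let $\psi$ be the image of $1_{H_0}$ under an endomorphism. It is $H_0$-invariant, and $\psi=\sum_{h\in H_0/H_n}h\zeta^n\psi$ for all positive multiples $n$ of $m$. For large $n$ this sum is supported in $H_0$. So every endomorphism is scalar.

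Let $C_1,\ldots,C_r$ be disjoint nonempty compact open subsets of $H$, let $\psi\in C_c^\infty(H,\ZZ)$ and let $k\geq1$. Jacobson's density theorem, applied $k$ times, gives $a\in A$ such that, modulo $p^k$, we have $a1_{C_1}\equiv\psi$ and $a1_{C_i}\equiv0$ for $i\geq2$.

Now let $V$ be the given subspace and let $f\in V$ have norm at most $1$. Modulo $p^k$ we can write $f\equiv\sum1_{C_i}\otimes s_i$, with $s_1=f(1)$. Choose $m$ such that $z^m$ fixes the $s_i$ modulo $p^k$. Then $af\equiv\psi\otimes f(1)$. Since $V$ is closed, it contains $\psi\otimes f(1)$. Hence $V=C_0(H,\tau)$, where $\tau$ is the closure of $\{f(1):f\in V\}$.
\end{proof}

We shall use Emerton's ordinary parts only through the following lemma.

\begin{lemm}\label{ord}
Let $\sigma$ be a right cuspidal representation of $M$, and let $M'R$ be a proper parabolic subgroup of $M$. Let $\zeta$ be central in $M'$ and contract $R$, and let $R_0\subset R$ be a compact open subgroup containing $R_1=\zeta R_0\zeta^{-1}$. Put $h=\sum_{r\in R_0/R_1}r\zeta$. Then $h^n\to0$ uniformly on compact subsets of $\sigma^{R_0}$.
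\end{lemm}

\begin{proof}
The representation $\Ord_{M'R}(\sigma)$ of $M'$ is admissible and unitary, and $\Ord_{M'R}$ is right adjoint to induction from the opposite parabolic subgroup \cite[Theorems 3.4.8 and 4.4.6]{E1}. An irreducible subrepresentation of $\Ord_{M'R}(\sigma)$ would contradict right cuspidality, so $\Ord_{M'R}(\sigma)=0$.

The operator $h$ is locally finite on $(\sigma^0/p^k)^{R_0}$, and $\Ord_{M'R}(\sigma^0/p^k)$ is the summand on which it is bijective \cite[Lemma 3.2.1 and Theorem 3.4.7]{E2}. For $s\in\sigma^{R_0}$, the sequence $h^{n!}s$ therefore converges to an element of $\Ord_{M'R}(\sigma)$, that is, to $0$. The lemma follows because $\|h\|\leq1$.
\end{proof}

\section{Study of $B$-stable subspaces}

The aim of this chapter is to prove Theorem C. We fix $\Pi$ and $V$ as in its statement.

\subsection{Supports in the flag variety}

Let $X=G/B$. For $x=gB$ put $V_x=gV$, and for a subset $\Omega$ of $X$ put
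\[ \Pi(\Omega)=\bigcap_{x\notin\Omega}V_x. \]
We think of this closed subspace as the vectors supported in $\Omega$. We have $g\Pi(\Omega)=\Pi(g\Omega)$ and $\Pi(\Omega)\cap\Pi(\Omega')=\Pi(\Omega\cap\Omega')$. Moreover $\Pi(X)=\Pi$, and $\Pi(\emptyset)=0$ by the hypothesis on $V$.

A compact subset of $X$ is a \emph{carrier} if $\Pi(\Omega)\neq0$ for each of its open neighbourhoods $\Omega$. Translates of carriers are carriers, and the empty set is not a carrier.

\begin{lemm}\label{basin}
Let $Y\subset X$ be closed and $B$-stable.
\begin{enumerate}
\item The set $\Nb Y$ is the union of the $\Nb vB/B$, for $v\in W$ such that $vB\in Y$.
\item If $\Nb Y$ contains a carrier, then $Y$ is a carrier.
\item Let $BwB/B$ be an open subset of $Y$, with complement $Y_w$. Then
\[ Y\cap\Nb wB/B=\{wB\}\quad\text{and}\quad\Nb Y=\Nb Y_w\sqcup\Nb wB/B. \]
\end{enumerate}
\end{lemm}

\begin{proof}
The sets $\Nb vB/B$ partition $X$. If $y\in\Nb vB/B$, then $t^ny\to vB$. This gives (1), and also the second equality in (3).

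The set $\Nb_0Y=JY$ is open and compact, and $\Nb Y$ is the increasing union of the $t^{-n}\Nb_0Y$. The compact sets $t^n\Nb_0Y=\Nb_nY$ decrease to $Y$. Hence a suitable power of $t$ moves a given compact subset of $\Nb Y$ into a given neighbourhood of $Y$. This gives (2).

Finally, let $y\in Y\cap\Nb wB/B$, so that $t^ny\to wB$. Since $Y_w$ is closed and $t$-stable, $y$ lies in $BwB/B\simeq N\cap w\Nb w^{-1}$. As $t^{-1}$ contracts this group, we must have $y=wB$.
\end{proof}

There are finitely many closed $B$-stable subsets of $X$, and $X$ is a carrier. From now on, $Y$ is a minimal closed $B$-stable carrier and $P$ is its stabilizer in $G$. Since $P$ contains $B$, it is a standard parabolic subgroup $MU$.

\begin{lemm}\label{proper}
We have $Y\neq X$ and $P\neq G$.
\end{lemm}

\begin{proof}
By Lemma \ref{core}, the space $V_0=\Pi(X\setminus JB/B)$ is nonzero. Let $w_0$ be the longest element of $W$. The carrier $w_0(X\setminus JB/B)$ avoids $\Nb w_0B/B=\{w_0B\}$. By Lemma \ref{basin}, the complement $X_{w_0}$ of the open cell is a carrier. So $Y\neq X$. As $Y\neq\emptyset$, we get $P\neq G$.
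\end{proof}

For a subset $C$ of $G/P$, put
\[ CY=\bigcup_{gP\in C}gY,\qquad\Pi[C]=\Pi(CY). \]
The space $\Pi[C]$ increases with $C$, and $g\Pi[C]=\Pi[gC]$. If $C$ is open and nonempty, then $CY$ is an open set containing a translate of $Y$, so $\Pi[C]\neq0$.

We view $\Ub$ as an open subset of $G/P$. For $\alpha\in\Delta$, let $\lambda_\alpha:\Nb\to U_{-\alpha}$ be the projection on the root subgroup of $-\alpha$, which includes that of $-2\alpha$. It is a homomorphism, and it kills the root subgroups of the other nondivisible negative roots. The minimality of $Y$ enters through the next proposition.

\begin{prop}\label{separation}
Let $\alpha\in\Delta\setminus\Delta_M$. If $C_1,C_2\subset\Ub$ are compact and have disjoint images under $\lambda_\alpha$, then $\Pi[C_1]\cap\Pi[C_2]=0$.
\end{prop}

\begin{proof}
The set $Y$ is the closure of the union of the cells that are open in it. If $w^{-1}\alpha<0$, then the closure of $BwB/B$ is stable under the parabolic subgroup $B\cup Bs_\alpha B$. This subgroup does not stabilize $Y$. So there is a cell $BwB/B$, open in $Y$, with $w^{-1}\alpha>0$. For this $w$, the group $\Nb\cap wBw^{-1}$ lies in the kernel of $\lambda_\alpha$.

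The compact set $\Omega=C_1Y\cap C_2Y$ lies in $\Nb Y$. Suppose that it contains a point $c_1y_1=c_2y_2$ of $\Nb wB/B$, with $c_i\in C_i$ and $y_i\in Y$. By Lemma \ref{basin}(3), we have $y_1=y_2=wB$. Then $c_1^{-1}c_2\in\Nb\cap wBw^{-1}$, so $\lambda_\alpha(c_1)=\lambda_\alpha(c_2)$, which is excluded.

Thus $\Omega\subset\Nb Y_w$. By minimality $Y_w$ is not a carrier, so neither is $\Omega$, by Lemma \ref{basin}(2). In particular $\Pi(\Omega)=0$.
\end{proof}

\subsection{Construction of a sheaf on $G/P$}

The functions $\lambda_\alpha$ see only the simple root directions. Their translates under $P$ see every direction, whatever the root system is.

\begin{lemm}\label{coord}
There exist $g_1,\ldots,g_m\in P$, roots $\alpha_1,\ldots,\alpha_m\in\Delta\setminus\Delta_M$ and a compact open neighbourhood $O$ of the origin of $G/P$, with $g_iO\subset\Ub$, such that the functions $\lambda_i(x)=\lambda_{\alpha_i}(g_ix)$ separate the points of $O$.
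\end{lemm}

\begin{proof}
An immersion is locally injective. So it suffices to show that the differentials at the origin of all the functions $x\mapsto\lambda_\alpha(gx)$, for $g\in P$ and $\alpha\in\Delta\setminus\Delta_M$, have no common kernel. This common kernel $\mathfrak{k}$ is a $P$-stable subspace of $\mathfrak{g}/\mathfrak{p}$.

Suppose $\mathfrak{k}\neq0$. Let $-\beta$ be a weight of $S$ on $\mathfrak{k}$ with $\beta$ of minimal height, and let $\xi\in\mathfrak{g}_{-\beta}$ represent a nonzero element of $\mathfrak{k}$. Then $[\mathfrak{n},\xi]\subset\mathfrak{p}$. For the Killing form, $\mathfrak{p}$ is orthogonal to $\mathfrak{u}$, so $\xi$ is orthogonal to $[\mathfrak{n},\mathfrak{u}]$.

The root $\beta$ occurs in $\mathfrak{u}$. It is not simple, since otherwise $d\lambda_\beta(\xi)\neq0$. In characteristic $0$, the Lie algebra $\mathfrak{n}$ is generated by the $\mathfrak{g}_\alpha$ with $\alpha\in\Delta$. Hence
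\[ \mathfrak{g}_\beta=\sum_{\alpha\in\Delta}[\mathfrak{g}_\alpha,\mathfrak{g}_{\beta-\alpha}]. \]
In each nonzero term, both factors lie in $\mathfrak{n}$ and one of them lies in $\mathfrak{u}$. So $\xi$ is orthogonal to $\mathfrak{g}_\beta$, which is absurd.
\end{proof}

The spaces $\Pi[C]$ need not be additive in $C$. We remedy this by putting, for $C$ compact open in $G/P$,
\[ \calE(C)=\bigcap_{\calP}\ \sum_{C'\in\calP}\Pi[C']\ \subset\ \Pi[C], \]
where $\calP$ runs through the finite partitions of $C$ into compact open sets. We say that $C$ is \emph{small} if it is contained in a translate of $\Ub$.

\begin{prop}\label{sheaf}
The space $\calE(C)$ is closed, it is nonzero if $C\neq\emptyset$, and $g\calE(C)=\calE(gC)$. We have
\[ \calE(C_1\sqcup C_2)=\calE(C_1)+\calE(C_2), \]
and this sum is direct if $C_1\sqcup C_2$ is small.
\end{prop}

\begin{proof}
Equivariance is clear. The sum attached to $\calP$ decreases when $\calP$ is refined. Let $K$ be a compact open subgroup stabilizing $C$. The $K$-stable partitions are cofinal, and their sums are closed $K$-stable subspaces of $\Pi$. By the descending chain condition,
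\begin{equation}\label{fine}
\calE(C)=\sum_{C'\in\calP}\Pi[C']\quad\text{for every sufficiently fine }\calP.
\end{equation}
This gives all the assertions except directness.

Since $z$ contracts $\Ub$, every small set has a translate inside $O$. So we may assume that $C_1\sqcup C_2\subset O$. Choose a finite partition of each $\lambda_i(O)$ into open and closed subsets. Pulling them back and intersecting gives a partition $\calP$ of $O$.

We claim that the sum of the $\Pi[C']$, for $C'\in\calP$, is direct. Suppose that a compact set $Q\subset O$ is cut into pieces $Q_1,\ldots,Q_k$ according to the values of a single function $\lambda_i$. Proposition \ref{separation}, translated by $g_i$, gives
\[ \Pi[Q_a]\cap\sum_{b\neq a}\Pi[Q_b]\ \subset\ \Pi[Q_a]\cap\Pi[Q\setminus Q_a]=0. \]
So the $\Pi[Q_a]$ are in direct sum inside $\Pi[Q]$. Applying this successively to $\lambda_1,\ldots,\lambda_m$ proves the claim.

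By Lemma \ref{coord} and compactness, partitions of this kind are cofinal among the partitions of $O$. We conclude by applying \eqref{fine} to $C_1$ and $C_2$.
\end{proof}

Choose a partition $\calP$ of $G/P$ into small compact open sets, and form the external direct sum
\[ E=\bigoplus_{C\in\calP}\calE(C). \]
By Proposition \ref{sheaf}, refining $\calP$ changes this Banach space only by a canonical topological isomorphism. Hence $G$ acts on $E$. The action is continuous and admissible, because some open subgroup stabilizes each summand.

Each compact open $C\subset G/P$ defines a continuous projector $1_C$ of $E$. These projectors add and multiply like characteristic functions, and $g1_Cg^{-1}=1_{gC}$. Summation defines a $G$-map $s:E\to\Pi$ with the following property:
\begin{equation}\label{local}
\text{if $C$ is small, then $s$ embeds $1_CE$ in $\Pi[C]$.}
\end{equation}
Thus $E\neq0$ is the space of global sections of a $G$-equivariant sheaf on $G/P$. Such sheaves, built from $(\phi,\Gamma)$-modules, appear in \cite{Co} and \cite{SVZ}.

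\subsection{From the sheaf to an induced representation}

To apply Mackey's imprimitivity argument we need the projectors $1_C$ to be uniformly bounded. This is not clear, because $s$ may have a kernel and we do not yet know that $E$ is unitary. Fix a compact open subgroup $K_0$ acting transitively on $G/P$, and a uniform open subgroup $K\subset K_0$. We use the notation of \S\ref{dimension}, with $j_0=j(E)$.

By (D1), the elements of $E^*$ that generate a $\Lambda$-module of codimension greater than $j_0$ form a proper submodule. This submodule does not change if $K$ is replaced by another compact open subgroup. It is therefore stable under $G$ and under the projectors $1_C$, each of which commutes with an open subgroup. We replace $E$ by the annihilator of this submodule. The new $E$ is nonzero, it still satisfies \eqref{local}, and every nonzero finitely generated $\Lambda$-submodule of $E^*$ has codimension $j_0$.

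\begin{lemm}\label{kernel}
We have $j(\ker s)>j_0$.
\end{lemm}

\begin{proof}
The complement of $\Ub$ in $G/P$ has measure zero for the $K_0$-invariant probability measure. Given $\varepsilon>0$, choose a compact open $C\subset\Ub$ of measure greater than $1-\varepsilon$. Choose an open normal subgroup $K'$ of $K_0$ that stabilizes $C$. If $K'$ has $b$ orbits on $G/P$, of which $a$ lie outside $C$, then $a<\varepsilon b$.

The group $K_0$ permutes these orbits $C'$ transitively. Hence the representation $T=\Ind_{K'}^{K_0}(1_{C'}E)$ does not depend on $C'$. By \eqref{local}, the projector $1-1_C$ is injective on $\ker s$. Inducing from $K'$ to $K_0$, we find
\[ (\ker s)\otimes L[K_0/K']\hookrightarrow T^{\oplus a},\qquad E\otimes L[K_0/K']\simeq T^{\oplus b}. \]
By \eqref{tensor}, this gives $e(\ker s)\leq\varepsilon\,e(E)$. So $e(\ker s)=0$.
\end{proof}

\begin{prop}\label{unitary}
The representation $E$ is unitary.
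\end{prop}

\begin{proof}
The image $s(E)$ is closed in $\Pi$. Its dual $A$ is a submodule of $E^*$ with quotient $(\ker s)^*$, and the unit ball $A^0$ of $A$ is a $G$-stable lattice. There is a lattice $D$ in $E^*$ such that $D\cap A=A^0$: take $A^0+p^nD'$, where $D'$ is any lattice and $n$ is large. The module $D/A^0$ has no $p$-torsion, and its codimension is at least $j_0+1$ by Lemma \ref{kernel}.

Let $g\in G$, and work over a uniform open subgroup of $K\cap gKg^{-1}$. The module $(gD+D)/D$ is killed by a power of $p$, and it is a quotient of $gD/A^0=g(D/A^0)$. By (D1) and (D2), its codimension is at least $j_0+2$. It follows that the finitely generated $\Lambda$-module
\[ D_g=D+\sum_{h\in KgK/K}hD \]
satisfies $j(D_g/D)\geq j_0+2$.

By (D4), all the $D_g$ lie in one finitely generated submodule of $E^*$. So $D^1=\sum_{g\in G}gD$ is a lattice. The norm $v\mapsto\sup_{\ell\in D^1}|\ell(v)|$ defines the topology of $E$ and is $G$-invariant.
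\end{proof}

\begin{prop}\label{mackey}
There are an admissible unitary representation $\sigma$ of $M$ and a $G$-isomorphism $E\simeq\Ind_P^G\sigma$ that is compatible with the projectors $1_C$.
\end{prop}

\begin{proof}
Give $E$ an invariant norm, and let $\Ub_0$ be a compact open subgroup of $\Ub$. The projectors $1_{g\Ub_0}$ are conjugate under isometries, so they all have the same norm. Every compact open subset of $G/P$ is a finite disjoint union of sets $g\Ub_0$. By the ultrametric inequality, the projectors $1_C$ are uniformly bounded. Replace the norm by $\sup_C\|1_Cv\|$. It is still invariant, and now $\|v\|=\max_{C\in\calP}\|1_Cv\|$ for every partition $\calP$ of $G/P$.

Let $o$ be the origin of $G/P$, and let $\sigma$ be the quotient of $E$ by the closure of $\bigcup_{o\notin C}1_CE$. It is a unitary representation of $P$, and the class $[v]$ of $v$ has norm $\inf_{o\in C}\|1_Cv\|$. Consider the map
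\[ E\to\Ind_P^G\sigma,\qquad v\mapsto\big(g\mapsto[g^{-1}v]\big). \]
It commutes with $G$ and with the projectors. It is isometric because $G/P$ is compact. At each point, the functions in its image take every value in $\sigma$. A partition of unity then shows that the image is dense, so the map is an isomorphism.

Put $\sigma_k=\sigma^0/p^k$. For a compact open subgroup $K'$, the module $\sigma_k^{K'\cap P}$ embeds in $(E^0/p^k)^{K'}$, so it is finite. There are arbitrarily small compact open subgroups $P'=M'U'$ of $P$ with $zU'z^{-1}\supset U'$. For such a group, $z$ maps the finite set $\sigma_k^{P'}$ bijectively onto its subset $\sigma_k^{zP'z^{-1}}$, so the two sets are equal. Iterating, we see that $\sigma_k^{P'}$ is fixed by $\bigcup_nz^nU'z^{-n}=U$. Hence $U$ acts trivially on $\sigma$, and $\sigma$ is admissible under $M$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $x_0$ be the origin of $X$, so that $V_{x_0}=V$. The set of $gP$ such that $x_0\notin gY$ is open and $B$-stable. It is nonempty by Lemma \ref{proper}. So it contains the open $B$-orbit of $G/P$, which is dense and is a translate of $\Ub$. For every compact open subset $C$ of this orbit we have $x_0\notin CY$, and hence $\Pi[C]\subset V$.

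Replace $\sigma$ by an irreducible subrepresentation. By \eqref{local}, the map $s:\Ind_P^G\sigma\to\Pi$ is nonzero and sends $(\Ind_P^G\sigma)_0$ into $V$.

Finally, write $\sigma$ as a quotient of $\Ind_{P'\cap M}^M\sigma'$, with $P'\subset P$ standard and $\sigma'$ right cuspidal. The resulting surjection $\Ind_{P'}^G\sigma'\to\Ind_P^G\sigma$ sends $(\Ind_{P'}^G\sigma')_0$ into $(\Ind_P^G\sigma)_0$. Its composite with $s$ is the required map.
\end{proof}

\section{Restriction of irreducible representations}

In this chapter we deduce Theorems A and B from Theorem C, and then give some consequences.

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem A(1)]
Let $\Pi$ be right cuspidal. A nonzero proper closed $B$-stable subspace would satisfy the hypothesis of Theorem C. We would get a nonzero map $\Ind_P^G\sigma\to\Pi$ with $P\neq G$, and it would be surjective by Lemma \ref{strict}. So $\Pi|_B$ is irreducible.

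Let $f:\Pi\to\Pi'$ be a $B$-map, and let $V\subset\Pi\oplus\Pi'$ be its graph. If $\bigcap_{g\in G}gV\neq0$, then this subrepresentation projects onto $\Pi$. It is therefore equal to $V$, and $f$ is $G$-equivariant.

Otherwise, Theorem C gives a nonzero map $\Ind_P^G\sigma\to\Pi\oplus\Pi'$, with $P\neq G$, that sends the generating subspace $(\Ind_P^G\sigma)_0$ into $V$. The projection $V\to\Pi$ is injective, so the composite $\Ind_P^G\sigma\to\Pi$ is nonzero. This contradicts right cuspidality.
\end{proof}

Let $\sigma$ be a right cuspidal representation of $M$. By Theorem A(1) for $M$ and Proposition \ref{cell}, each $I_w(\sigma)$ is irreducible under $B$. Thus $\Ind_P^G\sigma$ has length $|W/W_M|$ under $B$. We now show that the open cell behaves like a leading term.

\begin{prop}\label{leading}
Let $P=MU$ and $P'=M'U'$ be standard, and let $\sigma$ and $\sigma'$ be right cuspidal representations of $M$ and $M'$. Suppose that $(\Ind_{P'}^G\sigma')_0$ is a Jordan--H\"older factor of $(\Ind_P^G\sigma)|_B$. Then either $\dim U'<\dim U$, or $P'=P$ and $\sigma'\simeq\sigma$.
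\end{prop}

\begin{proof}
Write $(\Ind_{P'}^G\sigma')_0=C_0(H,\sigma')$, where $H=w_0\Ub{}'w_0^{-1}$. In this proof, $z$ and $\zeta$ are the elements attached in \S\ref{induction} to $P'$ and its open cell. Thus $\zeta$ contracts $H$, and $\zeta(\psi\otimes v)=\zeta\psi\otimes zv$. By hypothesis there is a $B$-isomorphism $\phi:C_0(H,\sigma')\to I_w(\sigma)$ for some $w$.

Put $R=H\cap wPw^{-1}$ and $H^-=H\cap w\Ub w^{-1}$. Then $H^-\subset N_w$, and multiplication $R\times H^-\to H$ is a homeomorphism. We claim that $R=1$.

Suppose that $R\neq1$. Let $wPw^{-1}$ act on $\sigma$ through conjugation by $w$. The map
\[ \mu:C_0(H,\sigma')\to\sigma,\qquad\mu(f)=\phi(f)(1), \]
is surjective and commutes with $R$ and $\zeta$. Let $R_0\subset R$ be a compact open subgroup such that the groups $R_n=\zeta^nR_0\zeta^{-n}$ decrease, and put $h=\sum_{r\in R_0/R_1}r\zeta$. Let $C\subset H^-$ be compact open, put $C_n=\zeta^{-n}C\zeta^n$, and let $v\in\sigma'$. Cutting $R_0$ into cosets of $R_n$ gives
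\begin{equation}\label{hecke}
\mu(1_{R_0C}\otimes v)=h^nv_n,\quad\text{where}\quad v_n=\mu(1_{R_0C_n}\otimes z^{-n}v)\in\sigma^{R_0}.
\end{equation}
The sequence $(v_n)$ is bounded. We show that $h^nv_n\to0$, distinguishing two cases.

Suppose first that $R\cap wUw^{-1}\neq1$. The normal subgroup $R_0\cap wUw^{-1}$ of $R_0$ acts trivially on $\sigma$. It is not contained in $R_1$, so its orbits on $R_0/R_1$ have cardinality divisible by $p$. Hence $\|h\|\leq|p|$, and $h^nv_n\to0$.

Otherwise $R$ is the unipotent radical of a proper parabolic subgroup of $wMw^{-1}$, with $\zeta$ central in a Levi factor, and $R$ normalizes $H^-$. By Lemma \ref{ord}, it is enough to show that the $v_n$ lie in a compact set. Choose $k\geq0$ such that $R_k$ normalizes $C$. Choose a compact open subgroup $H'$ of $H^-$ with $CH'=C$ and $\zeta H'\zeta^{-1}\subset H'$. Every set $R_0C_n$ is then invariant on the right under the compact open subgroup $H_0$ generated by $R_k$ and $H'$. So $v_n$ is a finite sum of vectors
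\[ \mu(1_{rcH_0}\otimes z^{-n}v)=r\cdot\phi(1_{H_0}\otimes z^{-n}v)(c^{-1}),\qquad r\in R_0,\ c\in H^-. \]
The $z^{-n}v$ form a relatively compact set, and so do the values of a relatively compact family in $C_0(N_w,\sigma)$. In a $p$-adic Banach space, the closed additive subgroup generated by a compact set is compact. So the $v_n$ lie in a compact set, as required.

In both cases \eqref{hecke} gives $\mu(1_{R_0C}\otimes v)=0$. As $R_0$, $C$ and $v$ vary, the $R$-translates of the $1_{R_0C}\otimes v$ span a dense subspace. So $\mu=0$, a contradiction. This proves the claim.

We now have $H\subset N_w$, and hence $\dim U'\leq\dim N_w\leq\dim U$. If $\dim U'=\dim U$, then $w$ corresponds to the open cell and $H=N_w=w_0\Ub w_0^{-1}$, so $P'=P$. By Proposition \ref{cell} for $\sigma'\oplus\sigma$, the graph of $\phi$ has the form $C_0(H,\tau)$. The subspace $\tau$ is then the graph of a $(B\cap M)$-isomorphism $\sigma'\to\sigma$. This isomorphism is $M$-equivariant by Theorem A(1).
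\end{proof}

\begin{proof}[Proof of Theorem A(2)]
Write $\Pi$ as a quotient of $I=\Ind_P^G\sigma$, with $\sigma$ right cuspidal, and put $I_0=(\Ind_P^G\sigma)_0$. Since $I|_B$ has length $|W/W_M|$, the length of $\Pi|_B$ is at most $|W/W_M|$.

The subspace $I_0$ is irreducible under $B$ and generates $I$ under $G$. So it meets every proper $G$-subrepresentation of $I$ trivially, and in particular it embeds in $\Pi$. It is not isomorphic to any other $I_w(\sigma)$, because the proof of Proposition \ref{leading} would give $\dim U\leq\dim N_w$.

It follows that a $G$-subrepresentation of $I$ is proper if and only if $I_0$ is not among its Jordan--H\"older factors under $B$. This property is preserved by finite sums, and $I$ has finite length. So $I$ has a largest proper subrepresentation, and $\Pi$ is its only irreducible quotient.

Suppose that $\Pi$ is also a quotient of $\Ind_{P'}^G\sigma'$, with $\sigma'$ right cuspidal. By symmetry we may assume that $\dim U'\geq\dim U$. Since $(\Ind_{P'}^G\sigma')_0$ embeds in $\Pi$, Proposition \ref{leading} gives $P'=P$ and $\sigma'\simeq\sigma$.
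\end{proof}

\begin{proof}[Proof of Theorem B]
We may replace $\Pi_1$ and $\Pi_2$ by their semisimplifications and remove their common constituents. Suppose that some constituent remains. Among those that remain, choose $\Pi'$ whose pair $(P',\sigma')$ has $\dim U'$ maximal. Say that $\Pi'$ occurs in $\Pi_1$.

Then $(\Ind_{P'}^G\sigma')_0$ is a Jordan--H\"older factor of $\Pi_1|_B$. So it is a factor of $\Pi|_B$ for some constituent $\Pi$ of $\Pi_2$. Let $(P,\sigma)$ be the pair of $\Pi$. By maximality and Proposition \ref{leading}, we have $P'=P$ and $\sigma'\simeq\sigma$. Theorem A(2) then gives $\Pi'\simeq\Pi$, a contradiction.
\end{proof}

\begin{rema}
The bound in Theorem A(2) is attained whenever $\Ind_P^G\sigma$ is irreducible. In general, the Jordan--H\"older factors of $\Pi|_B$ are among the $I_w(\sigma)$; we do not determine here which of the non-open cells occur.

The statement about $\Hom$ in Theorem A(1) is false without a hypothesis on $\Pi$. For $\GL_2(F)$, the continuous Steinberg representation embeds in $\Ind_B^G1$ under $B$ but not under $G$, as in characteristic $p$ \cite{Be,Pa}.
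\end{rema}

\subsection{Some consequences}

The first consequence is an analogue of Kirillov's conjecture on complex unitary representations of $\GL_n$.

\begin{coro}
A right cuspidal representation of $\GL_n(F)$ with a central character is irreducible under the mirabolic subgroup. Two such representations with the same central character are isomorphic if their restrictions to the mirabolic subgroup are.
\end{coro}

\begin{proof}
The product of the mirabolic subgroup and the centre contains $B$, so this follows from Theorem A(1).
\end{proof}

The second concerns representations of arbitrary length. For $\GL_2(F)$, Pa\v{s}k\=unas \cite{Pa} obtained the conclusion of (1) under the assumption that the reduction has finite length and that its constituents are supersingular representations or characters.

\begin{coro}
Let $\Pi$ be an admissible unitary representation of $G$.
\begin{enumerate}
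\item If all irreducible subquotients of $\Pi$ are right cuspidal, then every closed $B$-stable subspace of $\Pi$ is $G$-stable.
\item If a $G$-map from $\Pi$ onto a right cuspidal representation splits under $B$, then it splits under $G$.
\end{enumerate}
\end{coro}

\begin{proof}
Suppose that $V$ is closed and $B$-stable but not $G$-stable. Theorem C gives a nonzero map $\Ind_P^G\sigma\to\Pi/\bigcap_{g\in G}gV$ with $P\neq G$. Its image has finite length, so it has an irreducible quotient, and this quotient is not right cuspidal. This proves (1). For (2), apply Theorem A(1) to the splitting.
\end{proof}

Finally, the link between $\GL_2(\Qp)$ and $(\phi,\Gamma)$-modules in \cite{BB} starts from a description of the dual of the Banach representation by tempered distributions on $\Qp$. Such an embedding exists for every group, as soon as there is an eigenvector of finite slope.

\begin{coro}
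Let $\Pi$ be right cuspidal, let $N_0\subset N$ be a compact open subgroup, and let $\chi:Z\to L^\times$ be a character. Suppose that a nonzero $v\in\Pi^{N_0}$ satisfies
\[ \sum_{n\in N_0/yN_0y^{-1}}nyv=\chi(y)v \]
for all $y\in Z$ with $yN_0y^{-1}\subset N_0$. Then $1_{N_0}\mapsto v$ extends to a $B$-equivariant map $C_c^\infty(N,L)\otimes\chi\to\Pi$ with dense image. Consequently $\Pi^*$ embeds $B$-equivariantly in the space of linear forms $\nu$ on $C_c^\infty(N,L)\otimes\chi$ such that
\[ \sup_{n\in N,\ y\in Z}\big|\chi(y)\,\nu(1_{nyN_0y^{-1}})\big|<\infty. \]
\end{coro}

\begin{proof}
The relations satisfied by $v$ say that the rule $1_{nyN_0y^{-1}}\mapsto\chi(y)^{-1}nyv$ is compatible with cutting a coset into smaller ones. So it defines a $B$-equivariant map. Its image is dense by Theorem A(1). The bound holds because $\|nyv\|=\|v\|$.
\end{proof}

\end{document}
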